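\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Dense orbits for noncommuting toral endomorphisms]{Dense orbits in zero entropy for noncommuting toral endomorphisms}
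\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a totally irreducible and $T$ an ergodic endomorphism of $\T^d$. We show that almost every point of every $T$-invariant measure has a dense $S$-orbit, apart from explicit trivial exceptions, if and only if $S^a+S^{-a}\neq T^b+T^{-b}$ for all $a,b\geq1$. No commutativity, hyperbolicity or positive entropy is assumed. This solves two problems of Hochman. For totally irreducible $T$ the same condition characterizes the pairs which satisfy Furstenberg's density theorem for the sets $\{S^mT^nx\}$.
\end{abstract}

\maketitle

\section{Introduction}

A basic question about two maps of the same space is whether the orbit of a point under one of them restricts its orbit under the other. We study it for endomorphisms $S$ and $T$ of the torus $\T^d$. Write $D(S)$, $ND(S)$ and $Eq(S)$ for the sets of points whose forward $S$-orbit is dense, nondense and equidistributed. Since the work of Furstenberg \cite{F} one expects that, for unrelated $S$ and $T$, a small $T$-orbit is no obstacle to a dense $S$-orbit.

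Bergelson, Einsiedler and Tseng \cite{BET} proved that $D(S)\cap ND(T)$ has full Hausdorff dimension for suitable commuting pairs. Following work of Lytle and Maier \cite{LM}, Einsiedler and Maier \cite{EM} proved that $Eq(S)\cap ND(T)$ has full dimension for totally irreducible automorphisms with different weak stable subspaces. These theorems search among all nondense $T$-orbits. A much finer question is whether $D(S)$ meets a \emph{prescribed} $T$-invariant set, or has full measure for a prescribed $T$-invariant measure $\mu$.

For $\mu$ of positive entropy this is the subject of Host's theorem \cite{Host,HS} and of its versions on tori, see \cite[\S1.4]{H}. The first results in zero entropy are due to Hochman \cite{H}. He showed that almost every point of a nonatomic $\times a$-invariant measure on $\T$ has a dense $\times b$-orbit if $a$ and $b$ are multiplicatively independent. He extended this to commuting pairs on $\T^d$, under irreducibility and hyperbolicity assumptions. Commutativity is essential to his proofs, and he asked what happens without it, both for affine maps of the circle and for toral endomorphisms \cite[Problems 1.7 and 1.10]{H}. We show that the answer depends on a single matrix equation.

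\begin{definition}
$S$ and $T$ are \emph{resonant} if $S^a+S^{-a}=T^b+T^{-b}$ for some integers $a,b\geq1$.
\end{definition}

Below, $V_S^{0-}$ is the weak stable subspace of $S$ and $V_T^0$ is the central subspace of $T$. Subsets of $\R^d$ are identified with their images in $\T^d$.

\begin{theorem}\label{thm:ae}
Let $S$ be a totally irreducible and $T$ an ergodic endomorphism of $\T^d$, and assume that they are not resonant. Let $\mu$ be a $T$-invariant Borel probability measure and let $(r_m)_{m\geq0}$ be any sequence in $\T^d$. Then $(S^mx+r_m)_{m\geq0}$ is dense in $\T^d$ for $\mu$-almost every
\[
x\notin\Q^d+(V_S^{0-}\cap V_T^0).
\]
\end{theorem}

The main case is $r_m=0$. The excluded points then have nondense orbits for trivial reasons, so the theorem determines $D(S)$ up to a set which is null for all $T$-invariant measures.

\begin{corollary}\label{cor}
Let $S,T$ be as in Theorem~\ref{thm:ae}, and let $\mu$ be a nonatomic $T$-invariant probability measure.
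\begin{enumerate}
\item Suppose that $T$ is hyperbolic or $S$ is expanding, and let $t\in\T^d$. Then $x+t\in D(S)$ for $\mu$-almost every $x$. For every infinite $T$-minimal set $Z$, the set $D(S)\cap(Z+t)$ is a dense $G_\delta$ subset of $Z+t$.
\item If $S$ is a hyperbolic automorphism, then $\{S^mx: m\in\Z\}$ is dense for $\mu$-almost every $x$.
\end{enumerate}
\end{corollary}

Part (1) with $d=1$ solves \cite[Problem 1.7]{H}. Part (2) solves \cite[Problem 1.10]{H}, with orbits of automorphisms taken two-sided as in \cite[Theorem 1.9]{H}. That problem assumes that each eigenvalue of $S$ is multiplicatively independent of each eigenvalue of $T$. Nonresonance is much weaker. In odd dimension it holds for every noncommuting pair, even if $T$ is conjugate to $S$.

Our second theorem concerns every point. Furstenberg \cite{F} proved that $\{2^m3^nx\}$ is dense in $\T$ for irrational $x$. This was extended to commuting toral maps by Berend \cite{B1} and, in the nonhyperbolic case, by Wang \cite{W}. The theorems of Guivarc'h and Starkov \cite{GS} and of Muchnik \cite{Mu} for noncommuting matrices use the whole semigroup generated, which has exponential growth. We show that the words $S^mT^n$ suffice.

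\begin{theorem}\label{thm:all}
Let $S,T$ be totally irreducible endomorphisms of $\T^d$ which are not resonant. There is a subspace $V_{S,T}\subseteq V_T^{0-}$, given by \eqref{eq:VST}, such that
\[
\{S^mT^nx: m,n\geq0\}\ \text{ is dense in }\T^d\quad\text{for every }x\notin\Q^d+V_{S,T}.
\]
Moreover, for such $x$ and any $\varepsilon>0$, the set of $m$ for which $\{S^mT^nx: n\geq0\}$ is $\varepsilon$-dense has natural density one.
\end{theorem}

For example, let $S,T\in\SL_2(\Z)$ be hyperbolic with eigenvalues in different quadratic fields. Then $\{S^mT^nx\}$ is dense for every $x\in\T^2$ which is not rational.

The nonresonance condition cannot be weakened in either theorem.

\begin{theorem}\label{thm:res}
Let $S$ be totally irreducible, let $T$ be ergodic, and assume that they are resonant. Then $T$ has an ergodic invariant probability measure $\mu$ of positive entropy such that $\mu(\Q^d+V_T^{0-})=0$ and $\bigcup_{m,n\geq0}S^mT^n(\supp\mu)$ is nowhere dense.
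\end{theorem}

\subsection{Outline of paper}

The main idea is to replace a point $x$ by the sequence $(T^nx)_n$. On sequences, $T$ acts by the shift and $S$ acts term by term, and \emph{these two actions commute}. By the Cayley--Hamilton theorem all sequences that occur satisfy one linear recursion, so we obtain a $\Z^2$-action on a solenoid of dimension $d^2$. Related constructions were used by Berend \cite{B2} and by Gorodnik and Kadyrov \cite{GK} to study products of powers of algebraic numbers modulo one. Perturbations by an arbitrary sequence $r_m$ appear in the work of Kra \cite{K}. The difficulty is that our action may be reducible, nonhyperbolic and not diagonalizable, and may have rank one factors. The commuting theorems quoted above therefore do not apply to it.

Section 2 fixes notation and recalls the measure rigidity theorem of Einsiedler and Lindenstrauss \cite{EL}, which is our one deep input.

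In Section 3 we prove a rigidity theorem for random invariant sets of such actions. As in \cite{H}, the proof first produces entropy and then applies positive entropy rigidity. The first step builds on Furstenberg's use of difference sets.

In Section 4 we construct the commuting action and prove Theorems~\ref{thm:ae} and~\ref{thm:all}. Section 5 treats resonant pairs and contains examples.

\section{Preliminaries}

\begin{definition}
An \emph{endomorphism} of $\T^d$ is a $d\times d$ integer matrix with nonzero determinant. It is \emph{ergodic} if no eigenvalue is a root of unity. It is \emph{totally irreducible} if it is ergodic and all its positive powers have characteristic polynomials which are irreducible over $\Q$.
\end{definition}

We write $V_T^+,V_T^0,V_T^-\subseteq\R^d$ for the sums of the generalized eigenspaces of $T$ whose eigenvalues have modulus $>1$, $=1$ and $<1$, and put $V_T^{0-}=V_T^0\oplus V_T^-$. If $T$ is ergodic, Kronecker's theorem shows that $V_T^{0-}\cap\Q^d=\{0\}$, and in particular $V_T^+\neq\{0\}$. If $S$ is totally irreducible, the $S$-orbit of a point of $\Q^d+V_S^{0-}$ lies in finitely many translates of a bounded subset of $V_S^{0-}$, so it is not dense.

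Two nonzero algebraic numbers $\lambda,\kappa$ are \emph{independent} if $\lambda^m\kappa^n=1$ holds only for $m=n=0$. Otherwise they are \emph{dependent}.

\subsection{Solenoids}\label{sec:sol}

Fix an integer $Q\geq1$ and put $\A=\R\times\prod_{p\mid Q}\Q_p$. Let $M$ be a finite-dimensional vector space over $\Q$, and let $\Gamma$ be the $\Z[1/Q]$-span of a basis. Then $\Gamma$ is discrete and cocompact in $M_\A=M\otimes_\Q\A$. The quotient $X=M_\A/\Gamma$ is a solenoid, with dual group isomorphic to $\Z[1/Q]^{\dim M}$. Square brackets denote images in $X$. By duality, the closed connected subgroups of $X$ correspond bijectively to the subspaces $W\subseteq M$, through $X_W=[W_\A]$.

\begin{definition}
A pair $(\alpha,\beta)$ of commuting linear maps of $M\neq\{0\}$ with $\alpha\Gamma=\beta\Gamma=\Gamma$ is \emph{admissible} if $\alpha$ is diagonalizable over $\overline\Q$ and every joint eigenvalue $(\lambda,\kappa)$ of $(\alpha,\beta)$ is an independent pair.
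\end{definition}

Fix an admissible pair until the end of Section 3. It defines a $\Z^2$-action on $X$. Let $\beta_s$ be the semisimple part of $\beta$, which is a polynomial in $\beta$ with rational coefficients. For each factor of $\A$ we diagonalize $\alpha$ and $\beta_s$ simultaneously, over $\C$ or over a finite extension of $\Q_p$. This gives finitely many coordinate functions $\ell_i$ on $M_\A$ with
\[
\ell_i\circ\alpha=\lambda_i\ell_i,\qquad \ell_i\circ\beta_s=\kappa_i\ell_i .
\]
All absolute values extend the usual ones on $\R$ and $\Q_p$. We put $\|w\|=\max_i|\ell_i(w)|$ and give $X$ the quotient metric. Choose $L\geq1$ with $\|\alpha^{\pm1}w\|\leq L\|w\|$ for all $w$. Choose $\varepsilon_0>0$ such that the nonzero elements of $\Gamma$ have norm greater than $2L\varepsilon_0$. Then $\dist([w],0)=\|w\|$ whenever $\|w\|\leq L\varepsilon_0$.

Sorting the coordinates according to $|\lambda_i|>1$, $=1$ or $<1$ gives a decomposition
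\[
M_\A=V^+\oplus V^0\oplus V^-,
\]
which is preserved by every linear map commuting with $\alpha$. We put $V^{0-}=V^0\oplus V^-$. The closed balls of radius $R$ about $0$ in $V^0$ and $V^{0-}$ are denoted $B^0(R)$ and $B^{0-}(R)$. They are compact. We have
\begin{equation}\label{eq:irr}
M\cap V^{0-}=\{0\}.
\end{equation}
Indeed, an element of $\Gamma\cap V^{0-}$ has a bounded and hence finite forward $\alpha$-orbit, while no eigenvalue of $\alpha$ is a root of unity.

\subsection{Entropy and measure rigidity}

We write $h(\alpha,Y)$ for the topological entropy on a closed invariant set $Y$, and $h_\nu(\alpha)$ for the entropy of an invariant measure $\nu$. The points whose forward orbit stays within $\varepsilon_0$ of that of $y\in X$ lie in $y+[B^{0-}(\varepsilon_0)]$, and $\alpha$ does not expand $V^{0-}$. So $\alpha$ is entropy-expansive, and $\nu\mapsto h_\nu(\alpha)$ is \emph{upper semicontinuous} on the $\alpha$-invariant probability measures on $X$ \cite{Bo,Mi}.

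\begin{theorem}[{\cite[Theorem 1.3]{EL}}]\label{thm:EL}
Let $\Z^2$ act by automorphisms of a solenoid $X$ without virtually cyclic factors, and let $\nu$ be an invariant ergodic probability measure. Then there are a finite index subgroup $\Lambda\leq\Z^2$ and a decomposition $\nu=\frac1J(\nu_1+\dots+\nu_J)$ into $\Lambda$-invariant probability measures with the following property. Each $\nu_j$ is invariant under translation by a closed $\Lambda$-invariant subgroup $G_j$, and its image in $X/G_j$ has zero entropy for every element of $\Lambda$.
\end{theorem}

We use it in the following form.

\begin{lemma}\label{lem:EL}
Let $\nu$ be a probability measure on $X$ which is invariant and ergodic for the joint action of $\alpha$ and $\beta$, with $h_\nu(\alpha)>0$. Then there are $k\geq1$, a nonzero subspace $W\subseteq M$ and a probability measure $\nu'\ll\nu$ such that $W$ and $\nu'$ are invariant under $\alpha^k$ and $\beta^k$, and $\nu'$ is invariant under translation by $X_W$.
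\end{lemma}

\begin{proof}
On a nontrivial virtually cyclic factor, some $\alpha^m\beta^n$ with $(m,n)\neq(0,0)$ would act trivially. This contradicts admissibility, so Theorem~\ref{thm:EL} applies. Choose $k$ with $k\Z^2\subseteq\Lambda$ and $j$ with $h_{\nu_j}(\alpha^k)>0$. Put $\nu'=\nu_j$, and let $X_W$ be the identity component of $G_j$.

It remains to show that $W\neq\{0\}$. Otherwise $G_j$ is totally disconnected, so the duals of $X$ and $X/G_j$ span the same rational vector space. By Yuzvinskii's formula \cite{LW}, $\alpha^k$ then has the same finite entropy on $X$ and on $X/G_j$. For an invariant measure which is also $G_j$-invariant, the entropy on $X$ is the entropy on $X/G_j$ plus $h(\alpha^k,G_j)$ \cite{Th}. Applied to Haar measure this gives $h(\alpha^k,G_j)=0$. Applied to $\nu_j$ it then gives $h_{\nu_j}(\alpha^k)=0$, a contradiction.
\end{proof}

\section{Random invariant sets}

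In this section we study closed $\alpha$-invariant sets whose distribution is invariant under $\beta$. These are invariant random compacts in the terminology of Kra and Schmieding \cite{KS}. We have to allow additional factors on which there is no rigidity at all.

A \emph{rank one system} is a compact metric space with two commuting homeomorphisms, again called $\alpha$ and $\beta$, such that $\alpha^m\beta^n$ is the identity for some $(m,n)\neq(0,0)$. Let $\Omega_1,\dots,\Omega_s$ be rank one systems and put
\[
G=X\times\Omega_1\times\dots\times\Omega_s .
\]
The maps $\alpha$ and $\beta$ act diagonally on $G$, and $X$ acts by translation of the first coordinate. A subscript $X$ denotes the projection of a set or a measure to $X$. Let $\K$ be the space of nonempty closed sets $Y\subseteq G$ with $\alpha Y=Y$. It is compact in the Hausdorff metric, and $\beta$ acts on it as a homeomorphism.

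\begin{definition}
A subset $Y\subseteq X$ is \emph{elementary} if $qY\subseteq[B^0(R)]$ for some integers $q,R\geq1$. A subset $Y\subseteq G$ is \emph{large} if it contains $y+X_W$ for some $y\in G$ and some nonzero subspace $W\subseteq M$ which is invariant under $\alpha^k$ and $\beta^k$ for some $k\geq1$.
\end{definition}

\begin{theorem}\label{thm:random}
Let $\mathbb P$ be a $\beta$-invariant Borel probability measure on $\K$. Then for $\mathbb P$-almost every $Y$, either $Y_X$ is elementary or $Y$ is large.
\end{theorem}

\subsection{Elementary sets}

The first lemma will let us recognize elementary sets in Section 4.

\begin{lemma}\label{lem:shadow}
For every $R$ there is $\varepsilon>0$ such that any $y\in X$ with $\dist(\alpha^ny,[B^0(R)])\leq\varepsilon$ for all $n\geq0$ lies in $[B^{0-}(R+1)]$.
\end{lemma}

\begin{proof}
By \eqref{eq:irr} and the discreteness of $\Gamma$, there is $\varepsilon\in(0,1)$ such that no nonzero element of $\Gamma$ lies within $(L+1)\varepsilon$ of $B^0(2R)$. Write $\alpha^ny=[w_n]$ with $w_n$ within $\varepsilon$ of $B^0(R)$. Then $w_{n+1}-\alpha w_n$ belongs to $\Gamma$ and lies within $(L+1)\varepsilon$ of $B^0(2R)$, so it vanishes. Hence $\|\alpha^nw_0\|\leq R+1$ for all $n\geq0$, which means that $w_0\in B^{0-}(R+1)$.
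\end{proof}

\begin{lemma}\label{lem:diff}
Let $Y\subseteq X$ be closed with $\alpha Y=Y$. If $Y$ is not elementary, then $[z]\in Y-Y$ for some nonzero $z\in V^+\cup V^-$.
\end{lemma}

\begin{proof}
Suppose first that there are $w_j\notin V^0$ with $w_j\to0$ and $[w_j]\in Y-Y$. After passing to a subsequence and possibly inverting $\alpha$, every $w_j$ has a nonzero component in $V^+$. Let $n_j\geq0$ be minimal with $\|\alpha^{n_j}w_j\|\geq1$. For large $j$ these vectors have norm at most $L$, and their components in $V^{0-}$ tend to $0$. Any limit point $z$ is as required.

Otherwise there is $\eta>0$ such that any two points of $Y$ at distance at most $\eta$ differ by an element of $[B^0(\eta)]$. Let $[w]\in Y$. Two points of its orbit are $\eta$-close, so $(\alpha^j-\alpha^i)w\in\Gamma+V^0$ for some $i<j$. As $\alpha^j-\alpha^i$ is invertible on $M$, we get $w\in M+V^0$. So some positive multiple of $[w]$ lies in $[V^0]$. Covering $Y$ by finitely many $\eta$-balls with centers in $Y$, we see that $Y$ is elementary.
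\end{proof}

\subsection{From recurrence to entropy}

Let $c>0$ be the smallest nonzero value of $\bigl|\log|\lambda_i|\bigr|$.

\begin{lemma}\label{lem:entropy}
Let $z\in V^+\cup V^-$ be nonzero, and let $A\subseteq\N_0$ have positive upper density. Let $Z\subseteq X$ be closed, with $\alpha Z=Z$ and $[\beta^nz]\in Z$ for all $n\in A$. Then $h(\alpha,Z)\geq c$.
\end{lemma}

\begin{proof}
\emph{Reductions.} Inverting $\alpha$ if necessary, we assume $z\in V^+$. Let $\psi$ be a positive integer multiple of the nilpotent map $\beta-\beta_s$ with $\psi\Gamma\subseteq\Gamma$. Let $j\geq0$ be maximal with $\psi^jz\neq0$. We may replace $z$ by $\psi^jz$ and $Z$ by its factor $\psi^jZ$, and so assume that $\beta^nz=\beta_s^nz$ for all $n$. After applying a negative power of $\alpha$ we also have $\|z\|\leq\varepsilon_0/2$.

Every index $i$ with $\ell_i(z)\neq0$ has $|\lambda_i|>1$. Among these indices choose one for which $\theta=\log|\kappa_i|/\log|\lambda_i|$ is maximal, and write $\ell,\lambda,\kappa$ for $\ell_i,\lambda_i,\kappa_i$. For $n\geq0$ put
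\[
z_n=\alpha^{-\lceil\theta n\rceil}\beta^nz,\qquad u_n=\lambda^{-\lceil\theta n\rceil}\kappa^n .
\]
Maximality of $\theta$ gives $\|z_n\|\leq\|z\|$. Moreover $\ell(z_n)=u_n\ell(z)$ and $|\lambda|^{-1}<|u_n|\leq1$. For $n\in A$ we have $[z_n]\in Z$.

\emph{The numbers $u_n$ do not concentrate.} We claim that for small $r>0$ the set
\[
E(r)=\{n\in\Z: |\lambda^m\kappa^n-1|\leq r\text{ for some }m\in\Z\}
\]
has upper density $O(r)$.

Suppose that $\ell$ is complex valued. The group $\C^\times/\lambda^\Z$ is a two-dimensional torus, in which $\kappa$ has infinite order by independence. So it has a character $\chi$ such that $\chi(\kappa)$ is not a root of unity. For $n\in E(r)$ we have $|\chi(\kappa)^n-1|=O(r)$. The claim follows from the equidistribution of irrational rotations.

Suppose that $\ell$ takes values in an extension of $\Q_p$. The pairs $(m,n)$ with $|\lambda^m\kappa^n-1|\leq p^{-2}$ form a group. Since $|\lambda|>1$, the coordinate $n$ determines $m$, so the group is cyclic. If it is trivial the claim is clear. Otherwise let $(m_0,n_0)$ be a generator and put $\gamma=\lambda^{m_0}\kappa^{n_0}$. By independence $\gamma\neq1$. Since $|\gamma-1|\leq p^{-2}$, we have $|\gamma^t-1|=|t|_p|\gamma-1|$ for $t\in\Z$. So for $r\leq p^{-2}$ the set $E(r)$ consists of the numbers $tn_0$ with $|t|_p\leq r/|\gamma-1|$, and the claim follows again.

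If $|u_n-u_{n'}|\leq r$, then $n-n'\in E(|\lambda|r)$. Choose a maximal set $A_r\subseteq A$ such that $|u_n-u_{n'}|>r$ for distinct $n,n'\in A_r$. Then $A\subseteq A_r+E(|\lambda|r)$. Hence there is $c_1>0$ with $|A_r|\geq c_1/r$ for all small $r$.

\emph{Separated orbits.} For large $N$ take $r=\varepsilon_0|\lambda|^{-N}/|\ell(z)|$. For distinct $n,n'\in A_r$, the vector $w=z_n-z_{n'}$ satisfies $\|w\|\leq\varepsilon_0<\|\alpha^Nw\|$. At the first time $j\leq N$ with $\|\alpha^jw\|>\varepsilon_0$ we have $\|\alpha^jw\|\leq L\varepsilon_0$, and therefore $\dist([\alpha^jw],0)>\varepsilon_0$. Thus $Z$ contains an $(N+1,\varepsilon_0)$-separated set whose size is at least a constant times $|\lambda|^N$. It follows that $h(\alpha,Z)\geq\log|\lambda|\geq c$.
\end{proof}

The bound does not depend on the density of $A$. This allows the following passage to the limit.

\begin{proposition}\label{prop:entropy}
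Let $Y\subseteq X$ be closed and not elementary, with $\alpha Y=Y$. Suppose that for every $\eta>0$ the set $A_\eta$ of those $n\geq0$ for which $\beta^nY$ is within Hausdorff distance $\eta$ of $Y$ has positive upper density. Then $Y$ carries an $\alpha$-invariant probability measure of positive entropy.
\end{proposition}

\begin{proof}
Let $z$ be given by Lemma~\ref{lem:diff}, and let $Y_\eta$ be the closure of $\bigcup_{n\in A_\eta}\beta^nY$. Lemma~\ref{lem:entropy} applies to $Z=Y_\eta-Y_\eta$, which is a factor of $Y_\eta\times Y_\eta$. Hence $h(\alpha,Y_\eta)\geq c/2$. By the variational principle, $Y_\eta$ carries an $\alpha$-invariant probability measure of entropy at least $c/3$. Any weak$^*$ limit of these measures as $\eta\to0$ is carried by $Y$. By upper semicontinuity its entropy is at least $c/3$.
\end{proof}

\subsection{Lifting translation invariance}

The rank one systems are handled by a standard orthogonality argument.

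\begin{lemma}\label{lem:lift}
Let $H\leq X$ be a closed subgroup. Let $g$ be an automorphism of $X$ with $gH=H$, such that no nontrivial character of $H$ is periodic under $g$. Let $\Omega,\Omega'$ be compact metric spaces, and let $g$ also act by a homeomorphism on $\Omega$ and trivially on $\Omega'$. Let $\rho$ be a $g$-invariant probability measure on $X\times\Omega\times\Omega'$ whose projection to $X\times\Omega$ is $H$-invariant. Then $\rho$ is $H$-invariant.
\end{lemma}

\begin{proof}
Let $\chi$ be a character of $X$, let $\phi\in C(\Omega)$ and $\phi'\in C(\Omega')$, and put $F(x,\omega)=\chi(x)\phi(\omega)$. By the Stone--Weierstrass theorem it suffices to show that $\int F\phi'\,d\rho=0$ whenever $\chi$ is nontrivial on $H$.

Translation by $h\in H$ multiplies $F\circ g^n$ by $\chi(g^nh)$, and these characters of $H$ are distinct. By the assumption on the projection of $\rho$, the functions $F\circ g^n$ are therefore orthogonal in $L^2(\rho)$. Since $\rho$ and $\phi'$ are $g$-invariant,
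\[
\Bigl|\int F\phi'\,d\rho\Bigr|=\Bigl|\int\Bigl(\frac1N\sum_{n=0}^{N-1}F\circ g^n\Bigr)\phi'\,d\rho\Bigr|\leq\frac{\|\phi\|_\infty\|\phi'\|_\infty}{\sqrt N}
\]
for every $N$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:random}}

Like Schmieding \cite{Sc}, we work with measures on the closed set
\[
I=\{(y,Y)\in G\times\K: y\in Y\}.
\]
The useful point is that $\K$ is itself a rank one system, because $\alpha$ acts on it trivially.

\begin{proof}[Proof of Theorem~\ref{thm:random}]
Each of the two alternatives defines a $\beta$-invariant $F_\sigma$ subset of $\K$, since $M$ has only countably many subspaces. By the ergodic decomposition we may assume that $\mathbb P$ is ergodic and that $Y_X$ is almost surely not elementary. It then suffices to show that $Y$ is large with positive probability.

Choose $Y\in\supp\mathbb P$ such that $Y_X$ is not elementary and $\frac1N\sum_{n<N}\delta_{\beta^nY}\to\mathbb P$. Then $Y_X$ satisfies the hypotheses of Proposition~\ref{prop:entropy}. Invariant measures lift along factor maps of compact systems, so $Y$ carries an $\alpha$-invariant probability measure $\nu$ with $h_{\nu_X}(\alpha)>0$. Let $\rho$ be a weak$^*$ limit of
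\[
\frac1N\sum_{n=0}^{N-1}\beta^n_*(\nu\times\delta_Y).
\]
It is invariant under $\alpha$ and $\beta$, it is carried by $I$, and it projects to $\mathbb P$ on $\K$. All the measures $\beta_*^n\nu_X$ have the same entropy for $\alpha$. Entropy is affine and upper semicontinuous, so $h_{\rho_X}(\alpha)>0$.

Decompose $\rho$ into ergodic components for the $\Z^2$-action. Almost every component is carried by $I$ and projects to $\mathbb P$, as $\mathbb P$ is ergodic. The entropies of their projections to $X$ average to $h_{\rho_X}(\alpha)$. We may therefore assume that $\rho$ is ergodic.

Apply Lemma~\ref{lem:EL} to $\rho_X$ to obtain $k$, $W$ and $\nu'$. The density $d\nu'/d\rho_X$ is invariant under $\alpha^k$ and $\beta^k$. So the probability measure
\[
\rho'=\frac{d\nu'}{d\rho_X}\,\rho
\]
is invariant under $\alpha^k$ and $\beta^k$, and its projection $\nu'$ to $X$ is invariant under $H=X_W$.

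We now add the factors $\Omega_1,\dots,\Omega_s,\K$ one at a time. For each of them choose $g=(\alpha^m\beta^n)^k$, with $(m,n)\neq(0,0)$, which acts trivially on it. By admissibility no eigenvalue of $g$ on $W$ is a root of unity. As $H$ is connected, it has no nontrivial $g$-periodic character. So Lemma~\ref{lem:lift} extends the $H$-invariance to the product with the new factor. After $s+1$ steps we find that $\rho'$ is $H$-invariant.

The support of $\rho'$ is thus an $H$-invariant subset of $I$. Every $(y',Y')$ in it satisfies $y'+X_W\subseteq Y'$, so $Y'$ is large. Since $\rho'\ll\rho$, the large sets have positive $\mathbb P$-measure.
\end{proof}

\section{Density}

Throughout this section $S$ is totally irreducible, $T$ is ergodic, and they are not resonant. We also assume that
\begin{equation}\label{eq:ratio}
\text{no quotient of two distinct eigenvalues of $T$ is a root of unity.}
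\end{equation}
This is automatic in Theorem~\ref{thm:all}. In Theorem~\ref{thm:ae} we achieve it by replacing $T$ by a power, which preserves the hypotheses and does not change $V_T^0$.

\subsection{The commuting model}

On sequences $u=(u_n)_{n\in\Z}$ in $\Q^d$ define
\[
(\sigma u)_n=Su_n,\qquad(\tau u)_n=u_{n+1}.
\]
These maps commute. Let $f$ be the characteristic polynomial of $T$ and put $M=\ker f(\tau)$. This space has dimension $d^2$, and $\sigma$ and $\tau$ act invertibly on it. Their eigenvalues on $M$ are those of $S$ and of $T$ respectively, and $\sigma$ is diagonalizable. Define
\[
\iota:\Q^d\to M,\quad \iota v=(T^nv)_{n\in\Z},\qquad\qquad \ev:M\to\Q^d,\quad \ev(u)=u_0 .
\]
Then
\begin{equation}\label{eq:model}
\tau\iota=\iota T,\qquad \ev\sigma=S\ev,\qquad \ev\sigma^m\tau^n\iota=S^mT^n .
\end{equation}
The next lemma is the only place where nonresonance is used.

\begin{lemma}\label{lem:split}
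There are integers $a,b\geq1$ and a decomposition $M=M_0\oplus M_1\oplus M_2$, invariant under $\sigma$ and $\tau$, with the following properties.
\begin{enumerate}
\item All joint eigenvalues of $(\sigma,\tau)$ on $M_0$ are independent pairs.
\item We have $\sigma^a=\tau^b$ on $M_1$ and $\sigma^a=\tau^{-b}$ on $M_2$. Both spaces are zero unless $f$ is irreducible.
\item If $\iota_0,\iota_1,\iota_2$ are the components of $\iota$, then $\iota_0$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
If all joint eigenvalues are independent pairs, take $M_0=M$. Otherwise let $(\lambda,\kappa)$ be a dependent one. Neither number is a root of unity, so $\lambda^a=\kappa^{b'}$ with $a\geq1$ and $b'\neq0$. As $\lambda^a$ has degree $d$, so does $\kappa$. Hence $f$ is irreducible and $\tau$ is diagonalizable.

We may use the same $a$ for all dependent pairs. The logarithmic Weil height satisfies $a\operatorname{ht}(\lambda)=|b'|\operatorname{ht}(\kappa)$. Both heights are positive, and conjugate numbers have the same height. So $b=|b'|$ is also the same for all dependent pairs. Put $M_1=\ker(\sigma^a-\tau^b)$ and $M_2=\ker(\sigma^a-\tau^{-b})$. These spaces intersect trivially because $T$ is ergodic. The sum of the remaining joint eigenspaces is Galois invariant, and defines the rational subspace $M_0$.

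The kernel of $\iota_0$ is a $T$-invariant rational subspace. If it were nonzero it would be all of $\Q^d$, and then $(\sigma^a+\sigma^{-a})\iota=(\tau^b+\tau^{-b})\iota$. Applying $\ev$ and \eqref{eq:model} would give $S^a+S^{-a}=T^b+T^{-b}$.
\end{proof}

Choose bases of $M_0,M_1,M_2$. Choose $Q$ such that the matrices of $S^{\pm1}$, $T^{\pm1}$, $\sigma^{\pm1}$, $\tau^{\pm1}$, $\iota$ and $\ev$ have entries in $\Z[1/Q]$. As in \S\ref{sec:sol} we obtain solenoids $X_0,X_1,X_2$ and $\Sigma=\A^d/\Z[1/Q]^d$, and all these maps induce continuous homomorphisms. The pair $(\sigma,\tau)$ is admissible on $M_0$, while $X_1$ and $X_2$ are rank one systems.

Dividing $\Sigma$ by the image of $\prod_{p\mid Q}\Z_p^d$ gives a surjective homomorphism $\pi:\Sigma\to\T^d$ which commutes with integer matrices. If $w\in\A^d$ has real component $w_\infty$, then $\pi[w]\in w_\infty+\Q^d$. We put $\Theta=\pi\circ\ev:X_0\times X_1\times X_2\to\T^d$, so that
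\begin{equation}\label{eq:theta}
\Theta(\sigma^m\tau^n\iota\xi)=S^mT^n\pi(\xi)\qquad(\xi\in\Sigma,\ m,n\geq0).
\end{equation}
The following two lemmas translate the alternatives of Theorem~\ref{thm:random} back to the torus.

\begin{lemma}\label{lem:onto}
If $W\subseteq M_0$ is a nonzero subspace which is invariant under $\sigma^k$ and $\tau^k$ for some $k\geq1$, then $\Theta(X_W)=\T^d$.
\end{lemma}

\begin{proof}
By \eqref{eq:ratio} the function $t\mapsto t^k$ is injective on the spectrum of $\tau$, and its derivative does not vanish there. By Hermite interpolation $\tau$ is a polynomial in $\tau^k$, so $\tau W=W$. A nonzero shift-invariant space of sequences is not contained in the kernel of $\ev$. Hence $\ev(W)$ is a nonzero rational subspace, and it is invariant under $S^k$. By total irreducibility $\ev(W)=\Q^d$.
\end{proof}

\begin{lemma}\label{lem:descent}
Let $w\in\A^d$ and $v\in(M_0)_\A$ satisfy $\iota_0w-v\in M_0$. Suppose that $(\tau^nv)_{n\geq0}$ has a bounded subsequence. Then $\pi[w]\in z+\Q^d$ for some $z\in\R^d$ such that $\iota_0z$ is the real component of $v$.
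\end{lemma}

\begin{proof}
The map $\tau$ acts on $M'=M_0/\iota_0\Q^d$. Let $u'\in M'$ be the image of $\iota_0w-v$. In $M'_\A$ it equals the image of $-v$, so $(\tau^nu')_{n\geq0}$ has a bounded subsequence. This sequence lies in a finitely generated $\Z[1/Q]$-submodule of $M'$, which is discrete in $M'_\A$. Hence $u'$ is periodic under $\tau$, and $u'=0$ because $T$ is ergodic. Thus $v=\iota_0(w-e)$ for some $e\in\Q^d$, and we take $z=w_\infty-e$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ae}}

\begin{proof}[Proof of Theorem~\ref{thm:ae}]
We use Section 3 with $X=X_0$ and $(\alpha,\beta)=(\sigma,\tau)$. Let $\Omega=(\T^d)^\Z$, on which $\sigma$ acts as the left shift and $\tau$ as the identity. This is a rank one system. Setting $r_m=0$ for $m<0$, we regard $\mathbf r=(r_m)$ as a point of $\Omega$. Put $G=X_0\times X_1\times X_2\times\Omega$.

Lift $\mu$ to a $T$-invariant probability measure $\tilde\mu$ on $\Sigma$. For $\xi\in\Sigma$ let $Y(\xi)\in\K$ be the set of limit points of $\sigma^m(\iota\xi,\mathbf r)$ as $m\to+\infty$. The map $\xi\mapsto Y(\xi)$ is Borel, being an iterated pointwise limit of continuous maps. Since $\sigma$ and $\tau$ commute,
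\[
Y(T\xi)=\tau Y(\xi).
\]
So the distribution of $Y(\xi)$ under $\tilde\mu$ is $\tau$-invariant, and Theorem~\ref{thm:random} applies. Write $x=\pi(\xi)$.

\emph{Suppose that $Y(\xi)$ is large.} By Lemma~\ref{lem:onto}, the continuous map $(y,\omega)\mapsto\Theta(y)+\omega_0$ sends $Y(\xi)$ onto $\T^d$. By \eqref{eq:theta} it sends $\sigma^m(\iota\xi,\mathbf r)$ to $S^mx+r_m$. Hence this sequence is dense.

\emph{Suppose that the projection of $Y(\xi)$ to $X_0$ is elementary.} Then for some $q$ and $R$, the points $q\sigma^m\iota_0\xi$ approach $[B^0(R)]$ as $m\to\infty$. By Lemma~\ref{lem:shadow} they eventually lie in $[V^{0-}]$, and hence so does $q\iota_0\xi$. So $\xi$ belongs to one of the countably many compact sets
\[
E_{q,R}=\{\xi\in\Sigma: q\iota_0\xi\in[B^{0-}(R)]\},\qquad q,R\in\N .
\]
By Poincar\'e recurrence, after discarding a null set, we have $T^n\xi\in E_{q,R}$ for infinitely many positive and infinitely many negative $n$.

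Write $\xi=[w]$ and $q\iota_0\xi=[qv]$ with $v\in V^{0-}$. Then $\iota_0w-v\in M_0$. The space $V^{0-}$ is $\tau$-invariant, and it injects into $X_0$ by \eqref{eq:irr}. So $\|q\tau^nv\|\leq R$ at all the return times. Let $z$ be given by Lemma~\ref{lem:descent}, so that $x\in z+\Q^d$. As $\iota_0$ is injective, $T^nz$ has bounded subsequences for $n\to+\infty$ and for $n\to-\infty$. Hence $z\in V_T^0$.

The sequence $(\sigma^m\iota_0z)_{m\geq0}$ is bounded because $v\in V^{0-}$. If $M_1\oplus M_2\neq\{0\}$, then $T$ is diagonalizable and $(T^nz)_{n\in\Z}$ is bounded. By Lemma~\ref{lem:split}(2), the sequences $\sigma^m\iota_1z$ and $\sigma^m\iota_2z$ are then bounded as well. In either case $S^mz=\ev\sigma^m\iota z$ is bounded for $m\geq0$, so $z\in V_S^{0-}$. Thus $x\in\Q^d+(V_S^{0-}\cap V_T^0)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
In (1) we have $V_S^{0-}\cap V_T^0=\{0\}$, so the excluded set is countable. We take $r_m=S^mt$. An invariant probability measure on an infinite minimal set is nonatomic and has full support, and $D(S)$ is a $G_\delta$ set. This gives the second assertion.

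For (2) we apply Theorem~\ref{thm:ae} to $S$ and to $S^{-1}$. Almost every point with a nondense two-sided orbit lies both in $\Q^d+(V_S^-\cap V_T^0)$ and in $\Q^d+(V_S^+\cap V_T^0)$. Since $V_T^0\cap\Q^d=\{0\}$ and $V_S^-\cap V_S^+=\{0\}$, such a point is rational.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:all}}

Now let $T$ be totally irreducible. Denote by $\Pi_S^\lambda$ and $\Pi_T^\kappa$ the spectral projections of $S$ and $T$ on $\C^d$. We define
\begin{equation}\label{eq:VST}
V_{S,T}=\left\{z\in\R^d:\ \begin{array}{l}\Pi_S^\lambda\Pi_T^\kappa z=0\text{ for all independent pairs}\\ (\lambda,\kappa)\text{ with }\max(|\lambda|,|\kappa|)>1\end{array}\right\}.
\end{equation}
The component of $\iota z$ in the joint eigenspace for $(\lambda,\kappa)$ is the sequence $(\kappa^n\Pi_S^\lambda\Pi_T^\kappa z)_n$. So $z\in V_{S,T}$ if and only if $\iota_0z$ has bounded forward orbits under both $\sigma$ and $\tau$. As $\iota_0$ is injective, this gives $V_{S,T}\subseteq V_T^{0-}$.

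If all pairs of eigenvalues are independent, then $V_{S,T}$ is the largest $T$-invariant subspace of $V_S^{0-}\cap V_T^{0-}$. In that case $\{S^mT^nz: m,n\geq0\}$ is a bounded subset of $V_S^{0-}$ for $z\in V_{S,T}$, so every point excluded in Theorem~\ref{thm:all} is a true exception.

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Since $\tau$ is diagonalizable, we may exchange the roles of the two maps. We use Section 3 with $X=X_0$, $(\alpha,\beta)=(\tau,\sigma)$ and $G=X_0\times X_1\times X_2$.

Let $x\notin\Q^d+V_{S,T}$, and choose $\xi=[w]\in\Sigma$ with $\pi(\xi)=x$. Let $O$ be the closure of $\{\tau^n\iota\xi: n\geq0\}$. Consider a Hausdorff limit $O'=\lim_i\sigma^{m_i}O$ with $m_i\to\infty$. Then $\tau O'\subseteq O'$, so the set $Y(O')=\bigcap_{j\geq0}\tau^jO'$ belongs to $\K$.

We claim that $Y(O')_X$ is not elementary. Suppose that $qY(O')_X\subseteq[B^0(R)]$, and take $\varepsilon$ from Lemma~\ref{lem:shadow}. For some $j$ the set $q\tau^jO'_X$ lies within $\varepsilon/2$ of $[B^0(R)]$. Then $q\tau^j\sigma^{m_i}O_X$ lies within $\varepsilon$ of $[B^0(R)]$ for all large $i$. By Lemma~\ref{lem:shadow},
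\[
q\tau^j\sigma^{m_i}\iota_0\xi=[v_i]\quad\text{with }v_i\in B^{0-}(R+1).
\]
The vector $v=q^{-1}\tau^{-j}\sigma^{-m_i}v_i\in V^{0-}$ satisfies $\iota_0w-v\in M_0$. By \eqref{eq:irr} it does not depend on $i$, so $\sigma^{m_i}v$ is bounded. As $\sigma$ is diagonalizable, the whole forward $\sigma$-orbit of $v$ is bounded. So is its forward $\tau$-orbit. Lemma~\ref{lem:descent} now gives $x\in\Q^d+V_{S,T}$. This contradiction proves the claim.

Let $\mathbb P'$ be any weak$^*$ limit of $\frac1N\sum_{m<N}\delta_{\sigma^mO}$ on the space of nonempty closed subsets of $G$. It is $\sigma$-invariant and is carried by limits $O'$ as above. The map $O'\mapsto Y(O')$ is Borel and commutes with $\sigma$. By Theorem~\ref{thm:random} and the claim, $Y(O')$ is large for $\mathbb P'$-almost every $O'$. By Lemma~\ref{lem:onto} we get $\Theta(O')=\T^d$ almost surely.

The map $O'\mapsto\Theta(O')$ is continuous and $\mathbb P'$ was an arbitrary limit. Therefore
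\[
\frac1N\sum_{m=0}^{N-1}\delta_{\Theta(\sigma^mO)}\longrightarrow\delta_{\T^d}.
\]
By \eqref{eq:theta}, $\Theta(\sigma^mO)$ is the closure of $\{S^mT^nx: n\geq0\}$. This proves the last assertion of the theorem, which implies the first.
\end{proof}

\section{Resonant pairs}

It remains to prove Theorem~\ref{thm:res}. For a resonant pair, each $S$-orbit can be assembled from a forward and a backward $T$-orbit. So it suffices to start from a $T$-invariant set of small entropy.

\subsection{Invariant sets of small entropy}

The following lemma is standard for hyperbolic maps. We include a proof which allows central directions.

\begin{lemma}\label{lem:small}
Let $T$ be totally irreducible and let $\delta>0$. There is a closed set $Z\subseteq\T^d$ with $TZ\subseteq Z$ and $0<h(T,Z)<\delta$.
\end{lemma}

\begin{proof}
We use the supremum norm in a complex eigenbasis of $T$, and write $v=v^++v^{0-}$ according to $\R^d=V_T^+\oplus V_T^{0-}$. Choose $\varepsilon>0$ such that nonzero integer vectors have norm greater than $4\|T\|\varepsilon$.

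By irreducibility $V_T^+$ is dense in $\T^d$. So for each $y\in V_T^{0-}$ there are infinitely many $e\in\Z^d$ with $\|y-e^{0-}\|<\varepsilon$. By compactness there is a finite set $F\subseteq\Z^d$ which contains at least two such $e$ for every $y\in V_T^{0-}$ with $\|y\|\leq\varepsilon$.

For large $k$, consider all sequences $(x_n)_{n\geq0}$ in $\R^d$ with
\[
\|x_n\|\leq\varepsilon\quad\text{and}\quad e_n:=T^kx_n-x_{n+1}\in F\qquad\text{for all }n\geq0 .
\]
Their initial points define a closed set $Z_0\subseteq\T^d$ with $T^kZ_0\subseteq Z_0$. Put $Z=\bigcup_{0\leq j<k}T^jZ_0$.

Suppose that two such sequences share $e_0,\dots,e_{N-1}$ and are $\eta$-close at the times $0$ and $N$. Then they are $\eta$-close at all times in between, as one sees in each eigencoordinate. Hence $h(T^k,Z_0)\leq\log|F|$, and $h(T,Z)\leq\frac1k\log|F|<\delta$ for large $k$.

For the lower bound, start with $x_0^{0-}=0$. Choose $e_n\in F$ inductively so that $x_{n+1}^{0-}=T^kx_n^{0-}-e_n^{0-}$ has norm at most $\varepsilon$. There are at least two choices at each step. Put $x_n^+=\sum_{j\geq0}T^{-k(j+1)}e_{n+j}^+$, which has norm at most $\varepsilon$ if $k$ is large. This gives a sequence of the required kind.

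If two such sequences have $e_n\neq e_n'$, then $v=x_n-x_n'$ satisfies $\|v\|\leq2\varepsilon<\|T^kv\|$. For the first $j$ with $\|T^jv\|>2\varepsilon$, the distance from $T^jv$ to $\Z^d$ exceeds $2\varepsilon$. So $Z$ contains $2^N$ points which are $(Nk+1,2\varepsilon)$-separated, and $h(T,Z)\geq\frac1k\log2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:res}}

\begin{proof}[Proof of Theorem~\ref{thm:res}]
Let $S_1=S^a$ and $T_1=T^b$ satisfy $S_1+S_1^{-1}=T_1+T_1^{-1}$. Comparing eigenvalues gives $\lambda^a=\kappa^{\pm b}$ for some eigenvalues $\lambda$ of $S$ and $\kappa$ of $T$. So all positive powers of $\kappa$ have degree $d$, and $T$ is totally irreducible.

The matrix $\Delta=T_1-T_1^{-1}$ is invertible and commutes with $T_1$. Put
\[
A=(S_1-T_1^{-1})\Delta^{-1},\qquad B=(T_1-S_1)\Delta^{-1}.
\]
Using $S_1^2=S_1(T_1+T_1^{-1})-1$ we find
\begin{equation}\label{eq:AB}
A+B=1,\qquad S_1A=AT_1,\qquad S_1B=BT_1^{-1}.
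\end{equation}
If $B\neq0$, then $B$ is invertible by the irreducibility of $S_1$. In this case $\det S_1\det T_1=1$, so $T$ is an automorphism. Choose $q\geq1$ such that $qA$ and $qB$ are integer matrices.

By Lemma~\ref{lem:small} and the variational principle, $T$ has an ergodic measure $\mu$ of positive entropy whose support $Z$ satisfies $2h(T_1,Z)<h(S_1,\T^d)$. We have $TZ=Z$. The set $\Q^d+V_T^{0-}$ is a countable union of compact forward invariant sets of zero entropy, so it is $\mu$-null.

By \eqref{eq:AB}, the closed set $Z'=(qA)Z+(qB)Z$ contains $qZ$ and is $S_1$-invariant. The system $(Z',S_1)$ is a factor of $(Z\times Z,T_1\times T_1^{-1})$, or of $(Z,T_1)$ if $B=0$. So $h(S_1,Z')<h(S_1,\T^d)$ and $Z'\neq\T^d$. By ergodicity of $S_1$, the set $Z'$ has Lebesgue measure zero. Finally
\[
\bigcup_{m,n\geq0}S^mT^nZ\subseteq\Bigl\{y\in\T^d: qy\in\bigcup_{0\leq j<a}S^jZ'\Bigr\},
\]
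and the right-hand side is a closed null set.
\end{proof}

\subsection{Examples}

\emph{Odd dimension.} Suppose that $A$ and $B$ in \eqref{eq:AB} are both nonzero. Then $T_1$ is conjugate to its inverse. Its eigenvalues come in pairs $\kappa^{\pm b}$, so $d$ is even. For odd $d$, resonance therefore means that $S^a=T^{\pm b}$. Since $S$ is a polynomial in $S^a$, this forces $S$ and $T$ to commute. So in odd dimension every noncommuting pair, with $S$ totally irreducible and $T$ ergodic, is nonresonant.

\emph{Dimension two.} For $S\in\SL_2(\Z)$ the matrix $S^a+S^{-a}$ is the scalar $\operatorname{tr}S^a$. The units of a real quadratic field form a group of rank one. So two hyperbolic elements of $\SL_2(\Z)$ are resonant exactly when their eigenvalues generate the same field. If the fields differ, then so do the stable lines, and $V_{S,T}=\{0\}$. For instance, let
\[
S=\begin{pmatrix}2&1\\1&1\end{pmatrix},\qquad T=\begin{pmatrix}2&3\\1&2\end{pmatrix},\qquad T'=\begin{pmatrix}1&1\\1&2\end{pmatrix}.
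\]
Then $\{S^mT^nx\}$ is dense for every nonrational $x$. On the other hand $\{S^m(T')^nx\}$ is nowhere dense for uncountably many $x$, although $S$ and $T'$ do not commute.

\emph{Equal stable subspaces.} In \cite[\S5.3]{EM} there is a pair of noncommuting hyperbolic automorphisms of $\T^4$ with $V_S^-=V_T^-$, to which neither \cite{BET} nor \cite{EM} applies. Both maps are totally irreducible, and their eigenvalues generate $\Q(\sqrt2,\sqrt3)$ and $\Q(\sqrt2,\sqrt5)$. Hence all pairs of eigenvalues are independent. So $D(S)$ has full measure for every nonatomic $T$-invariant probability measure, and $\{S^mT^nx\}$ is dense if and only if $x\notin\Q^4+V_T^-$.

\subsection{Concluding remarks}

Theorems~\ref{thm:ae} and~\ref{thm:res} decide, for totally irreducible $S$ and ergodic $T$, when the typical points of all $T$-invariant measures have dense $S$-orbits, apart from the trivial exceptions. We obtain density and not equidistribution. As noted in \cite{H}, equidistribution would settle Furstenberg's $\times2,\times3$ conjecture already for $d=1$. Our proofs also give no rate. Finally, total irreducibility of $S$ is what turns a coset of $X_W$ into the whole torus in Lemma~\ref{lem:onto}. We do not know the correct statement for reducible $S$.

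\end{document}
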